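\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim}{Claim}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}

\title[The dichotomy for the dimension of SRB measure]{An elementary proof of the dichotomy for the dimension of SRB measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the skew product
$$T(x,y)=(bx \bmod 1,\ \gamma y+\phi(x)),$$
with $b\ge2$ an integer, $0<\gamma<1$, and $\phi$ real analytic of period one. Using Hochman's inverse theorem for entropy, Ren proved that the SRB measure of $T$ either lives on an analytic graph or has dimension $\min\{2,1+\frac{\log b}{\log 1/\gamma}\}$. We give a short, self-contained proof that uses no entropy. Curves that make up a singular planar measure have only one slope at almost every point, and we apply this fact to the unstable curves and to all their derivatives. The proof also shows that the SRB measure is absolutely continuous whenever $b\gamma>1$ and the attractor is not a graph.
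\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $b\ge2$, a number $\gamma\in(0,1)$ and a real analytic $\Z$-periodic function $\phi:\R\to\R$, and let
$$T:[0,1)\times\R\to[0,1)\times\R,\qquad T(x,y)=(bx\bmod 1,\ \gamma y+\phi(x)).$$
The orbit of Lebesgue almost every point equidistributes with respect to one probability measure $\omega$, the SRB measure of $T$. Its support $F$ is the solenoidal attractor.

The lower and upper \emph{local dimensions} of a measure $\mu$ at a point $z$ are the lower and upper limits of $\log\mu(B(z,r))/\log r$ as $r\to0$. If both are equal to a constant $\beta$ at $\mu$-almost every point, then $\mu$ is \emph{exact dimensional} and we put $\dim(\mu)=\beta$. Hausdorff dimension is denoted by $\dim_H$. The words ``singular'' and ``absolutely continuous'' refer to planar Lebesgue measure unless another measure is named. We prove the following.

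\begin{mainthm}
The measure $\omega$ is exact dimensional, and exactly one of these alternatives occurs:
\begin{enumerate}
\item[(i)] $F$ is the graph of a real analytic function;
\item[(ii)] $\dim_H(F)=\dim(\omega)=\min\{2,1+\frac{\log b}{\log 1/\gamma}\}$.
\end{enumerate}
For fixed $b$ and fixed non-constant $\phi$, only finitely many $\gamma\in(0,1)$ lead to (i). In addition, if $b\gamma>1$ and (ii) holds, then $\omega$ is absolutely continuous.
\end{mainthm}

Apart from its last sentence, this is the main theorem of Ren \cite{Ren}. The last sentence appears to be new, and it comes out of the proof with no extra work.

\medskip
{\bf Historical remarks.} Tsujii \cite{Tsujii} introduced the maps $T$ as smooth relatives of the fat baker's transformations of Alexander and Yorke \cite{AY}. For $b\gamma>1$ he proved that $\omega$ is absolutely continuous for $C^2$-generic $\phi$, by an $L^2$ estimate for transversal unstable curves. Avila, Gou\"ezel and Tsujii \cite{AGT} studied the smoothness of the density. Through a theorem of Ledrappier \cite{Led}, the measure $\omega$ is tied to the dimension of the graphs of Weierstrass-type functions. Shen \cite{Shen} settled the classical Weierstrass function with integer base in this way.

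Ren and Shen \cite{RS} proved a dichotomy for all analytic Weierstrass-type functions with integer base, using the entropy method of \cite{Hoch,BHR}. Ren's proof in \cite{Ren} follows the same strategy. It combines a Ledrappier--Young formula, exponential separation, entropy porosity, special partitions of the space of words, and Hochman's inverse theorem. Li, Pan, Tong and Xu \cite{LPTX} have since extended the Weierstrass dichotomy to finite smoothness, using the inverse theorem and the Balog--Szemer\'edi--Gowers theorem. Liu \cite{Liu} has extended it to real bases by occupation estimates. Leclerc and Ren \cite{LR} proved Fourier decay for general analytic skew products. They ask whether the SRB measure must be absolutely continuous when the map expands area and the attractor is not a graph. The Main Theorem answers this for the maps $T$.

Our main tool, Proposition \ref{prop:slope}, is an easy case of a known fact: a planar measure that decomposes along curves in two independent directions is absolutely continuous. This goes back to Alberti \cite{Alb} and Alberti, Cs\"ornyei and Preiss \cite{ACP}; see \cite{DPR} for higher dimensions and \cite{BO} for $L^2$ bounds. We prove the case we need by counting crossings, much as in \cite{Tsujii}. The contribution of this paper is to apply it to every derivative of the unstable curves, which replaces the entropy method. Beyond basic analysis, we rely only on Birkhoff's theorem and the two textbook facts stated in Sect.~\ref{sec:pre}.

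\medskip
{\bf Organization.} In Sect.~\ref{sec:main} we state Theorem A and derive the Main Theorem from it. Sect.~\ref{sec:pre} collects the basic properties of $\omega$. In Sect.~\ref{sec:trans} we show that if $\omega$ is singular and non-degenerate, then its symbolic coding is injective off a null set. In Sect.~\ref{sec:proofA} we compute the dimension in that case and prove Theorem A.

\section{Main findings and proof of Main Theorem}\label{sec:main}

\subsection{Theorem A}
Let $\varLambda=\{0,1,\dots,b-1\}$, let $\Sigma$ be the space of sequences $\bj=j_1j_2\ldots$ with entries in $\varLambda$, and let $\nu$ be the uniform Bernoulli measure on $\Sigma$. Put $[\bj]_n=j_1+j_2b+\dots+j_nb^{n-1}$ and
\begin{equation}\label{eq:S}
S(x,\bj)=\sum_{n=1}^{\infty}\gamma^{n-1}\phi\Big(\frac{x+[\bj]_n}{b^n}\Big),\qquad x\in\R,\ \bj\in\Sigma .
\end{equation}
Since $\phi$ has a bounded holomorphic extension to a horizontal strip, each $S(\cdot,\bj)$ is real analytic on $\R$. Derivatives are always taken in $x$. Termwise differentiation shows that each $S^{(k)}$ is bounded and continuous on $\R\times\Sigma$.

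Let $X=[0,1)\times\Sigma$, let $\PP$ be the product of Lebesgue measure and $\nu$, and define
$$G:X\to[0,1)\times\R,\qquad G(x,\bj)=(x,S(x,\bj)).$$
Then $\omega=G\PP$ and $F=G(X)$; see \cite[Section 2]{Tsujii} or Sect.~\ref{sec:pre} below. Throughout we write
$$s=\frac{\log b}{\log 1/\gamma},\qquad\text{so that }\gamma^s=b^{-1}.$$

\begin{definition}[\cite{RS}]
The condition (H) holds if $S(\cdot,\bi)\not\equiv S(\cdot,\bj)$ whenever $\bi\ne\bj$.
\end{definition}

\begin{thmA}
Under the condition (H), the measure $\omega$ is exact dimensional and
$$\dim_H(F)=\dim(\omega)=\min\{2,1+s\}.$$
If moreover $b\gamma>1$, then $\omega$ is absolutely continuous.
\end{thmA}

The idea is as follows. By ergodicity, $\omega$ is absolutely continuous or singular, and only the singular case needs work. In that case the point $(x,S)$ almost surely determines the slope $S'$. For $k\ge1$, the graphs of the functions $S^{(k)}(\cdot,\bj)$ always fill a set of zero area, because differentiation improves the contraction rate from $\gamma$ to $\gamma b^{-k}<1/b$. For the same reason as before, then, $(x,S^{(k)})$ determines $S^{(k+1)}$. So $(x,S)$ determines the whole Taylor series, and hence $\bj$. Once the coding is injective, a simple count gives the dimension $1+s$.

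\subsection{Proof of Main Theorem}
We first decide when (H) holds. Write $e(t)=e^{2\pi it}$ and $\phi(x)=\sum_{k\in\Z}\hat\phi(k)e(kx)$. By analyticity, $|\hat\phi(k)|\le Ce^{-c|k|}$ for some $C,c>0$. Put
$$a_k=a_k(\gamma)=\sum_{n=0}^\infty\gamma^n\hat\phi(b^nk),\qquad k\in\Z .$$
The next dichotomy is known from \cite{RS} and \cite{GS}; see \cite[Section 2]{Ren}. We give a direct proof by Fourier series, of the kind used for Weierstrass-type functions in \cite{KMY} and \cite[Section 2]{Liu}.

\begin{theorem}\label{thm:H}
\leavevmode
\begin{enumerate}
\item[(1)] If $a_k=0$ for every $k$ not divisible by $b$, then there is a real analytic function $\psi$ with $S(\cdot,\bj)=\psi$ for all $\bj\in\Sigma$.
\item[(2)] If $a_k\neq0$ for some $k$ not divisible by $b$, then (H) holds.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The numbers $a_k$ decay exponentially and satisfy $a_{-k}=\overline{a_k}$, so $\psi(x)=\sum_k a_{bk}e(kx)$ is real analytic and $\Z$-periodic. From $a_k=\hat\phi(k)+\gamma a_{bk}$ and the hypothesis we get
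$$\phi(x)+\gamma\psi(x)=\sum_k a_ke(kx)=\sum_k a_{bk}e(bkx)=\psi(bx).$$
After substituting $\phi(x)=\psi(bx)-\gamma\psi(x)$, the series \eqref{eq:S} telescopes to $\psi(x)$.

(2) Fix such a $k$, and let $m\ge1$. In the absolutely convergent expansion
$$S(x,\bj)=\sum_{n\ge1}\sum_{l\in\Z}\gamma^{n-1}\hat\phi(l)\,e\big(l[\bj]_n/b^n\big)\,e\big(lx/b^n\big),$$
the frequency $l/b^n$ equals $k/b^m$ exactly when $n\ge m$ and $l=b^{n-m}k$. For such $n$ we have $[\bj]_n\equiv[\bj]_m \pmod{b^m}$. Therefore
$$\lim_{L\to\infty}\frac1L\int_0^LS(x,\bj)\,e(-kx/b^m)\,dx=\gamma^{m-1}a_k\,e\big(k[\bj]_m/b^m\big).$$
Suppose that $S(\cdot,\bi)\equiv S(\cdot,\bj)$. Then $b^m$ divides $k([\bi]_m-[\bj]_m)$ for every $m$. Given $n\geq 1$, take $m=n+|k|$. No prime divides $k$ more than $|k|$ times, so $b^n$ divides $[\bi]_m-[\bj]_m$. This says that $\bi$ and $\bj$ have the same first $n$ digits. Hence $\bi=\bj$.
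\end{proof}

\begin{proof}[Proof of the Main Theorem]
In case (1) of Theorem \ref{thm:H}, $F$ is the graph of $\psi$ and $\omega$ is the lift of Lebesgue measure to it. So (i) holds and $\omega$ is exact dimensional of dimension one. In case (2), Theorem A gives exact dimensionality, (ii), and absolute continuity when $b\gamma>1$. The alternatives (i) and (ii) exclude each other because $\min\{2,1+s\}>1$.

If $\phi$ is non-constant, then $\hat\phi(b^nk)\ne0$ for some $n\ge0$ and some $k$ not divisible by $b$. For this $k$, the power series $a_k(\gamma)$ defines a non-zero entire function of $\gamma$, which has finitely many zeros in $[0,1]$. Alternative (i) can hold only at these zeros.
\end{proof}

\section{Preliminaries}\label{sec:pre}

\subsection{The baker's map}
Define a bijection $\tau:X\to X$ by
$$\tau(x,j_1j_2j_3\ldots)=\Big(\frac{x+j_1}b,\ j_2j_3\ldots\Big).$$
Expanding $x$ in base $b$ identifies $(X,\PP,\tau)$ with a two-sided Bernoulli shift, so $\tau$ preserves $\PP$ and is ergodic. By \eqref{eq:S},
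\begin{equation}\label{eq:rec}
S(x,\bj)=\phi\Big(\frac{x+j_1}b\Big)+\gamma S(\tau(x,\bj)),
\end{equation}
that is, $T\circ G\circ\tau=G$. Thus $G\PP$ is $T$-invariant and ergodic. It projects to Lebesgue measure on $[0,1)$, and $T$ contracts vertical lines, so Lebesgue almost every point is generic for it. This shows that $\omega=G\PP$. Since $G$ is continuous and $\Sigma$ is compact, the support of $\omega$ is $G(X)$.

Suppose that $\bi$ and $\bj$ have the same first $n$ digits. Then $\tau^n(x,\bi)$ and $\tau^n(x,\bj)$ have the same first coordinate, and \eqref{eq:rec} gives
\begin{equation}\label{eq:scale}
S(x,\bi)-S(x,\bj)=\gamma^n\big(S(\tau^n(x,\bi))-S(\tau^n(x,\bj))\big).
\end{equation}
Also, differentiating \eqref{eq:S} and cancelling the first $n$ terms, we find constants $C_k$ with
\begin{equation}\label{eq:tail}
|S^{(k)}(x,\bi)-S^{(k)}(x,\bj)|\le C_k(\gamma b^{-k})^n,\qquad k\ge0 .
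\end{equation}

\begin{lemma}\label{lem:pure}
The measure $\omega$ is either absolutely continuous or singular.
\end{lemma}

\begin{proof}
Suppose that $\omega(E)>0$ for a Borel set $E$ of zero area. The set $\bigcup_{n\ge0}T^{-n}E$ has zero area because $T$ is piecewise a diffeomorphism, and it has full $\omega$-measure by ergodicity.
\end{proof}

\subsection{Dimension of measures}
We use two standard facts about Radon measures on $\R^2$.
\begin{enumerate}
\item[(D1)] If $\mu\ll\lambda$, then $\mu(B(z,r))/\lambda(B(z,r))$ has a positive finite limit as $r\to0$, for $\mu$-almost every $z$ \cite[Theorem 2.12]{Mat}. At such points $\mu$ and $\lambda$ have the same lower and upper local dimensions.
\item[(D2)] If $\mu$ is exact dimensional and $E$ is a Borel set with $\mu(E)>0$, then $\dim_H(E)\ge\dim(\mu)$. This is the mass distribution principle \cite[Proposition 4.9]{Fal}.
\end{enumerate}
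Note also that local dimensions can be computed along any geometric sequence of radii.

\begin{lemma}\label{lem:upper}
We have $\dim_H(F)\le1+s$, and the upper local dimension of $\omega$ is at most $1+s$ at every point of $F$.
\end{lemma}

\begin{proof}
Cover $X$ by at most $2\gamma^{-n}b^n=2\gamma^{-(1+s)n}$ sets $R$, each the product of a subinterval of $[0,1)$ of length $\gamma^n$ and a cylinder of length $n$. By \eqref{eq:tail} and the boundedness of $S'$, each $G(R)$ has diameter $O(\gamma^n)$. These sets cover $F$, and $\omega(G(R))\ge\PP(R)=\gamma^{(1+s)n}$. Both assertions follow.
\end{proof}

\section{Transversality}\label{sec:trans}

Let $f:[0,1]\times\Sigma\to\R$ be twice differentiable in $x$, with $f$, $f'$ and $f''$ continuous. Write $G_f(x,\bj)=(x,f(x,\bj))$.

\begin{proposition}\label{prop:slope}
If $G_f\PP$ is singular, then there is a Borel set $X_f\subset X$ with $\PP(X_f)=1$ such that, for $(x,\bi),(x,\bj)\in X_f$,
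$$f(x,\bi)=f(x,\bj)\quad\Longrightarrow\quad f'(x,\bi)=f'(x,\bj).$$
\end{proposition}

\begin{proof}
Let $M\ge1$ bound $|f'|$ and $|f''|$. Fix rational numbers $p<q$, and put
$$c=q-p,\qquad X^-=\{f'<p\},\qquad X^+=\{f'>q\},\qquad\mu^\pm=G_f(\PP|_{X^\pm}).$$
Let $\mathcal Q_r$ be the grid of half-open squares of side $r$ in $\R^2$.

\begin{claim}
There is a constant $C$ such that $\sum_{Q\in\mathcal Q_r}\mu^-(Q)\mu^+(Q)\le Cr^2$ for $0<r\le c/(2M)$.
\end{claim}

The sum is the $\PP\times\PP$-measure of the set of pairs $((x,\bi),(x',\bj))\in X^-\times X^+$ whose images under $G_f$ lie in the same square. Fix $\bi$ and $\bj$, and let $h=f(\cdot,\bj)-f(\cdot,\bi)$. Any such pair satisfies
\begin{equation}\label{eq:cross}
|x-x'|\le r,\qquad |h(x)|\le r+Mr\le2Mr,\qquad h'(x)\ge c-Mr\ge c/2 .
\end{equation}
Cut $[0,1]$ into $L=\lceil 8M/c\rceil$ equal intervals. If one of them contains a point where $h'\ge c/2$, then $h'\ge c/4$ on all of it, because $|h''|\le2M$. The part of that interval where $|h|\le2Mr$ then has length at most $16Mr/c$. So the set of $(x,x')$ satisfying \eqref{eq:cross} has area at most $32LMr^2/c$. Integrating over $\bi$ and $\bj$ proves the claim.

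\smallskip
Let $\rho=\mu^-\wedge\mu^+$ be the largest measure dominated by both $\mu^-$ and $\mu^+$. Let $K$ be a compact set of zero area, and let $N_r$ be the number of squares of $\mathcal Q_r$ that meet $K$. Then $N_rr^2\to0$ as $r\to0$. By the Cauchy--Schwarz inequality and the claim,
$$\rho(K)^2\le N_r\sum_{Q\in\mathcal Q_r}\rho(Q)^2\le CN_rr^2\longrightarrow0 .$$
By inner regularity, $\rho$ is absolutely continuous. It is also dominated by the singular measure $G_f\PP$, so $\rho=0$. Thus $\mu^-$ and $\mu^+$ are mutually singular.

Choose a Borel set $E$ with $\mu^-(E)=\mu^+(\R^2\setminus E)=0$, and delete from $X$ the null sets $X^-\cap G_f^{-1}E$ and $X^+\setminus G_f^{-1}E$. No remaining point of $X^-$ has the same image as a remaining point of $X^+$. Doing this for all rational pairs $p<q$ leaves the required set $X_f$.
\end{proof}

The next statement is the key step of the paper.

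\begin{theorem}\label{thm:inj}
If (H) holds and $\omega$ is singular, then $G$ is injective on a Borel set of full $\PP$-measure.
\end{theorem}

\begin{proof}
The measure $G_{S^{(k)}}\PP$ is singular for every $k\ge0$. For $k=0$ this is the hypothesis. For $k\ge1$, \eqref{eq:tail} shows that every vertical section of the $\sigma$-compact set $G_{S^{(k)}}(X)$ is covered by $b^n$ intervals of total length at most
$$C_kb^n(\gamma b^{-k})^n\le C_k\gamma^n\longrightarrow0 .$$
So this set has zero area by Fubini's theorem.

Proposition \ref{prop:slope} therefore applies to every $f=S^{(k)}$. Let $(x,\bi)$ and $(x,\bj)$ be points of the full measure set $\bigcap_{k\ge0}X_{S^{(k)}}$ with $S(x,\bi)=S(x,\bj)$. By induction, $S^{(k)}(x,\bi)=S^{(k)}(x,\bj)$ for all $k$. Analyticity gives $S(\cdot,\bi)\equiv S(\cdot,\bj)$, and (H) gives $\bi=\bj$.
\end{proof}

\section{Proof of Theorem A}\label{sec:proofA}

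\subsection{The lower bound for an injective coding}
The following is the case without overlaps of the Ledrappier--Young formula \cite{LY,Led}. In this case a direct count suffices.

\begin{proposition}\label{prop:lower}
If $G$ is injective on a Borel set of full $\PP$-measure, then the lower local dimension of $\omega$ is at least $1+s$ at $\omega$-almost every point.
\end{proposition}

\begin{proof}
Fix $\eps\in(0,1)$. Choose a compact set $K\subset X$ with $\PP(K)>1-\eps$ on which $G$ is injective. By compactness there is $\delta>0$ such that
\begin{equation}\label{eq:gap}
|S(x,\bi)-S(x,\bj)|>\delta\qquad\text{whenever }(x,\bi),(x,\bj)\in K\text{ and }i_1\ne j_1 .
\end{equation}
Let $X_N$ be the set of $\xi\in X$ such that, for every $n\ge N$, at most $\eps n$ of the indices $0\le k<n$ satisfy $\tau^k\xi\notin K$. By Birkhoff's theorem, the sets $X_N$ increase to a set of full measure.

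Fix $n\ge N$, a point $x\in[0,1)$ and an interval $I$ of length $\delta\gamma^n$, and let
$$A=\{\bj\in\Sigma:\ (x,\bj)\in X_N,\ S(x,\bj)\in I\}.$$
The \emph{record} of $\bj\in A$ is the word obtained from $j_1\ldots j_n$ by replacing $j_{k+1}$ with the symbol $*$ whenever $\tau^k(x,\bj)\in K$.

The record determines $j_1\ldots j_n$. Indeed, suppose that $\bi,\bj\in A$ have the same record and first differ at a position $k+1\le n$. The record must have $*$ in this position, so $\tau^k(x,\bi)$ and $\tau^k(x,\bj)$ both lie in $K$. Then \eqref{eq:scale} and \eqref{eq:gap} give $|S(x,\bi)-S(x,\bj)|>\delta\gamma^k$, which exceeds the length of $I$.

A record has at most $\eps n$ letters other than $*$. So the number of records is at most
$$\sum_{l\le\eps n}\binom nl b^l\le\eps^{-\eps n}\sum_{l=0}^n\binom nl(b\eps)^l=\big(\eps^{-\eps}(1+b\eps)\big)^n=\gamma^{-\eta n},$$
where the last equality defines $\eta=\eta(\eps)$, and $\eta\to0$ as $\eps\to0$. Hence
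$$\nu(A)\le b^{-n}\gamma^{-\eta n}=\gamma^{(s-\eta)n}.$$

Integrating in $x$, we see that $\omega_N=G(\PP|_{X_N})$ gives mass at most $\delta\gamma^{(1+s-\eta)n}$ to every axis-parallel square of side $\delta\gamma^n$, for $n\ge N$. Thus $\omega_N$ has lower local dimension at least $1+s-\eta$ everywhere. Since $\omega_N\le\omega$, (D1) gives the same bound for $\omega$ at $\omega_N$-almost every point. The measures $\omega_N$ increase to $\omega$, so the bound holds $\omega$-almost everywhere. Now let $\eps\to0$ along a sequence.
\end{proof}

\subsection{The proof of Theorem A}
By Lemma \ref{lem:pure} there are two cases. If $\omega$ is absolutely continuous, then it is exact dimensional of dimension $2$ by (D1). If $\omega$ is singular, then it is exact dimensional of dimension $1+s$ by Theorem \ref{thm:inj}, Proposition \ref{prop:lower} and Lemma \ref{lem:upper}. In both cases $\dim(\omega)\ge\min\{2,1+s\}$. On the other hand, (D2) and Lemma \ref{lem:upper} give
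$$\dim(\omega)\le\dim_H(F)\le\min\{2,1+s\},$$
so equality holds throughout.

Finally, if $b\gamma>1$, then $1+s>2$. The singular case is then impossible, and $\omega$ is absolutely continuous. \qed

\end{document}
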